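\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[unicode]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exs}[thm]{Examples}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Kb}{\overline K}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\zs}{\mathbf o}
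\newcommand{\dd}{\mathfrak d}

\begin{document}

\title[Ramified covers of abelian varieties]{On Hilbert's irreducibility theorem for abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Corvaja, Demeio, Javanpeykar, Lombardo and Zannier extended Hilbert's irreducibility theorem to abelian varieties over finitely generated fields of characteristic zero. We prove this theorem in positive characteristic, in a stronger form which answers the analogue of a question of Serre: in a Zariski dense group of rational points, those which lift to a ramified separable cover have density zero.
\end{abstract}
\maketitle

\section{Introduction}

Our purpose is to carry over to positive characteristic, and to sharpen, the following version of Hilbert's irreducibility theorem. It extends earlier work of Zannier \cite{Za} on powers of an elliptic curve.

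\begin{thm}[{\cite[Theorems 1.3 and 1.4]{CDJLZ}}]\label{char0}
Let $A$ be an abelian variety over a finitely generated field $K$ of characteristic zero, $\Om\subset A(K)$ a Zariski dense subgroup, and $\pi:Y\to A$ a finite surjective morphism with $Y$ normal and integral. If $\pi$ is not \'etale, then some coset of a subgroup of finite index of $\Om$ is disjoint from $\pi(Y(K))$. If $\pi$ has no non-trivial \'etale subcover, then there is such a coset over which all fibres of $\pi$ are integral.
\end{thm}

This leaves two questions open. The first is what happens in characteristic $p$: Theorem \ref{char0}, like the theory of the weak Hilbert property surveyed in \cite{FJ}, is confined to characteristic zero. The second is how many points lift. The index of the coset is not controlled, so the theorem allows the great majority of the points of $\Om$ to come from $Y(K)$. Serre \cite[\S5.4, Problem]{Se} asked, over number fields, whether such points form only a small part of $A(K)$, and Theorem \ref{char0} is presented in \cite{CDJLZ} as a partial answer. We settle both questions over all finitely generated fields of positive characteristic, taking ``small'' to mean ``of density zero''.

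One cannot do this by showing that $Y(K)$ is not Zariski dense. When $A$ has a constant part, the Frobenius morphism can make $Y(K)$ dense even if $Y$ is of general type (Examples \ref{examples}).

The proof measures in two ways how often a point $y\in Y(K)$, seen as a curve, meets the ramification divisor. On the one hand, it must do so often. To see this, we translate $\pi(y)$ along a fixed curve in $A$ and apply the Hodge index theorem to the inverse image of the surface so obtained. On the other hand, for most points it does so rarely. Over a coset of $p^m\Om$, the cover can be replaced by one defined over $K^{p^m}$. Along most of its ramification divisor the new cover is normal but not geometrically normal, and rational points can approach such a divisor only near a subset of codimension two. Irreducibility then follows because every subgroup of the Galois group which does not contain the inertia defines a ramified subcover.

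The text is organized as follows. Section \ref{s:heights} collects what we need about heights, including a bound for greatest common divisors which holds outside a set of density zero. Section \ref{s:covers} contains three lemmas on ramification. The lower bound just described is proved in Section \ref{s:lower}, and the descent to $K^{p^m}$ is studied in Section \ref{s:frob}. In Section \ref{s:curve} the two are combined to give the geometric form of our result; see Theorem \ref{geometric}. (All covers are separable.)
\\[1ex]
{\bf Theorem}. {\it Let $K$ be the function field of a curve over an algebraically closed field of characteristic $p>0$, and $A$ an abelian variety over $K$. Let $\Om\subset A(K)$ be a finitely generated subgroup whose image in each non-zero quotient of $A_{\Kb}$ contains a point of positive canonical height. Then, for every ramified cover $\pi:Y\to A$, the set $\Om\cap\pi(Y(K))$ has density zero in $\Om$.}
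\\[1ex]
In Section \ref{s:hilbert} we pass to finitely generated fields, where the condition on heights disappears; see Theorem \ref{main}.
\\[1ex]
{\bf Theorem}. {\it Let $A$ be an abelian variety over a finitely generated field $K$ of characteristic $p>0$, and $\Om\subset A(K)$ a Zariski dense subgroup. If $\pi:Y\to A$ is a ramified cover, then $\Om\cap\pi(Y(K))$ has density zero in $\Om$. If $\pi$ has no non-trivial \'etale subcover, then the points of $\Om$ with integral fibre form a set of density one, which contains a coset of a subgroup of finite index.}
\\[1ex]
For example, if $K$ is a global function field and $A(K)$ is dense of rank $r$, then only $o(N^{r/2})$ of the points of canonical height at most $N$ lift to a given ramified cover. We also show that an abelian variety over any function field of characteristic $p$ acquires the weak Hilbert property over a finite extension (Corollary \ref{potential}).

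In characteristic zero, the last statement is due to Javanpeykar \cite{Ja}. He deduces it from the work of Xie and Yuan \cite{XY} on the geometric Bombieri--Lang conjecture, since completed for covers of abelian varieties by Gao \cite{Ga}. That work is set over the complex numbers and is not used here. For $\dim A=1$ our theorems can be derived from the Mordell conjecture in characteristic $p$ \cite{Sa,Vo}. Several of our tools have precedents. Corvaja and Zannier \cite{CZ08} and Yamanoi \cite{Ya} bound the contact with a ramification divisor by the contact with a subset of codimension two. Descent to $K^{p^m}$ on cosets of $p^m\Om$ is familiar from the Mordell--Lang problem \cite{AV,Hr}. Lemma \ref{avoid} is a higher dimensional form of the reason why a curve that changes genus has few points \cite{Sa,Vo}. Finally, bounding a greatest common divisor by counting sections is done in \cite{Ba,Ma}.

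We should add that our method gives no rate of decay, and that it says nothing about Serre's question over number fields.

\subsection*{Notations and standard terminology}
\begin{enumerate}[(1)]
\item The letter $k$ denotes an algebraically closed field of characteristic $p>0$, and $C$ a smooth, projective and connected curve over $k$. In Sections \ref{s:heights}, \ref{s:lower}, \ref{s:frob} and \ref{s:curve} we have $K=k(C)$. We write $K^s\subset\Kb$ for the separable and algebraic closures of $K$.
\item $A$ is an abelian variety of dimension $g\ge1$ over $K$, and $t_a$ is translation by $a$. The stabilizer $\Stab(D)$ of an effective divisor is a subgroup \emph{scheme}, possibly non-reduced.
\item A \emph{cover} is a finite, surjective and generically \'etale morphism $\pi:Y\to A$ with $Y$ normal and integral. It is \emph{ramified} if it is not \'etale. Following \cite{BP}, it is \emph{genuinely ramified} if it does not factor through an \'etale cover of degree $>1$.
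\item $R_\pi\subset Y$ is the locus where $\pi$ is not \'etale and $B_\pi=\pi(R_\pi)$, both with their reduced structure. They have pure codimension one \cite[X.3.1]{SGA1}.
\item Given a finitely generated abelian group $\Om$ of rank $r$, we fix a norm on $\Om\otimes\RR$ and let $\Om_T$, for $T\ge1$, be the set of elements of $\Om$ of norm at most $T$. Thus $\#\Om_T$ is asymptotic to a constant multiple of $T^r$. The \emph{density} of $S\subset\Om$ is the limit of $\#(S\cap\Om_T)/\#\Om_T$, if it exists. Having density zero does not depend on the norm.
\item The letter $c$ stands for positive constants, which may change from line to line.
\end{enumerate}

\section{Preliminaries on heights}\label{s:heights}

Let $Z$ be a closed subscheme of a projective $K$-scheme $X$. Extend $X$ to a projective $C$-scheme, and $Z$ to a closed subscheme of it. A point $x\in X(K)$ outside $Z$ extends to a section. For $v\in C(k)$, let $\la_{Z,v}(x)\ge0$ be the order at $v$ of the pull-back of the ideal of $Z$ by this section, and put $h_Z(x)=\sum_v\la_{Z,v}(x)$. When $K$ is replaced by a finite extension, we divide by the degree, so that heights do not change.

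We write $\la\lesssim\mu$ if $\la_v(x)\le\mu_v(x)+c_v$, where the $c_v$ are independent of $x$ and almost all zero. We write $\la\approx\mu$ if this holds in both directions. Up to $\approx$, the function $\la_Z$ does not depend on the choices made. The following rules are standard; see \cite{Si} and \cite[Chapters 5 and 10]{La}.

\begin{enumerate}[(H1)]
\item We have $\la_{Z\cap Z'}\approx\min(\la_Z,\la_{Z'})$, $\la_{f^{-1}(Z)}\approx\la_Z\circ f$ and $\la_\emptyset\approx0$. If $Z\subset Z'$, then $\la_Z\lesssim\la_{Z'}$.
\item If the support of $Z$ lies in the union of the supports of $Z_1,\ldots,Z_s$, then $\la_Z\lesssim c\sum\la_{Z_i}$.
\item On effective Cartier divisors, $\la_D$ is additive in $D$, and $h_D$ agrees outside $D$ with a Weil height for $\cO(D)$ up to $O(1)$.
\item On an abelian variety, a Weil height is the sum of a quadratic form, a linear form and a bounded function. The quadratic form depends only on the algebraic equivalence class of the line bundle.
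\end{enumerate}

For a symmetric ample line bundle, the quadratic form in (H4) is the \emph{canonical height}. It is non-negative. The points where it vanishes form a subgroup which is independent of the bundle, and a point belongs to this subgroup if and only if its image under an isogeny does. Constant points of a constant abelian variety have canonical height zero.

\begin{dfn}\label{mobile}
A finitely generated subgroup $\Om\subset A(K)$ is \emph{mobile} if its image in every non-zero quotient of $A_{\Kb}$ contains a point of positive canonical height.
\end{dfn}

A mobile subgroup is Zariski dense, as one sees on dividing by its closure. For the rest of this section $\Om$ is mobile, of rank $r$. By (H4), any Weil height on $A$ is $O(T^2)$ on $\Om_T$.

\begin{lem}\label{closed}
Let $W\subsetneq A$ be closed.
\begin{enumerate}
\item For each $M$ there are $Q_1,\ldots,Q_M\in\Om$ such that no point lies on more than $g$ of the translates $W-Q_i$.
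\item The set $W\cap\Om$ has density zero.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The tuples $(a_0,\ldots,a_g)$ for which the $W-a_i$ have a common point form the image of a morphism $A\times W^{g+1}\to A^{g+1}$. This image is closed, of dimension at most $g+(g+1)(g-1)<g(g+1)$. Now use that $\Om^M$ is dense in $A^M$.

(2) Let $b$ bound the norms of the $Q_i$. Then $M\cdot\#(W\cap\Om_T)\le g\cdot\#\Om_{T+b}$, and $M$ is arbitrary.
\end{proof}

\begin{lem}\label{large}
Let $B\ne0$ be an effective divisor on $A$. Then
\[
\lim_{\delta\to0^+}\ \limsup_{T\to\infty}\ \frac{\#\{P\in\Om_T\setminus B\,:\,h_B(P)\le\delta T^2\}}{\#\Om_T}=0 .
\]
\end{lem}

\begin{proof}
Over $\Kb$, the divisor $B$ is the pull-back of an ample divisor on the non-zero quotient $A/\Stab(B)^0_{\rm red}$ \cite[\S6]{Mu}. As $\Om$ is mobile, the quadratic part $\hat h_B$ of $h_B$ is a non-zero, positive semi-definite form on $\Om\otimes\RR$. On $\Om_T\setminus B$ we have $h_B=\hat h_B+O(T)$. So the limit superior is at most the proportion of the volume of the unit ball on which $\hat h_B\le2\delta$, and this tends to zero with $\delta$.
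\end{proof}

In codimension two the situation is the opposite one.

\begin{prp}\label{gcd}
Let $Z\subset A$ be a closed subscheme of codimension at least two, and let $\ep>0$. Then the set
\[
S_T=\{P\in\Om_T\setminus Z\,:\,h_Z(P)>\ep T^2\}
\]
has $o(T^r)$ elements.
\end{prp}

\begin{proof}
If $g=1$, then $Z$ is empty, so assume $g\ge2$. Fix a very ample line bundle $L$. For $a\in A(K)$ and $d\ge1$ we have $t_{-a}^*L^d\simeq L^d\otimes\alpha$ with $\alpha\in\mathrm{Pic}^0(A)$. The bundle $L^3\otimes\alpha^{-1}$ is globally generated, so it has a section vanishing at no associated point of $Z$. Therefore
\[
h^0(Z-a,L^d)\le h^0(Z,L^{d+3})\le c_1d^{g-2},
\]
with $c_1$ independent of $a$ and $d$.

Given $M$, choose $Q_1,\ldots,Q_M$ as in Lemma \ref{closed}(1) for $W=Z$, and put $d=\lfloor\sqrt{c_1M}\rfloor+1$. Since $h^0(A,L^d)\ge d^g>Mc_1d^{g-2}$, some $D\in|L^d|$ contains all the schemes $Z-Q_i$. Any $g+1$ of these have empty intersection, so (H1) gives
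\[
\sum_{i=1}^M\la_{Z-Q_i}\lesssim g\,\la_D .
\]
Let $b$ bound the norms of the $Q_i$. Summing over $v$, we find for $P\in\Om_{T+b}\setminus D$ that
\[
\sum_{i=1}^Mh_Z(P+Q_i)\le g\,d\,c_2T^2+O(T),
\]
where $c_2$ does not depend on $M$. We add these inequalities over all such $P$. By Lemma \ref{closed}(2), for each $i$ all but $o(T^r)$ points of $S_T$ occur among the $P+Q_i$. Hence
\[
\limsup_{T\to\infty}\frac{\#S_T}{\#\Om_T}\le\frac{g\,d\,c_2}{M\ep},
\]
and the right hand side tends to zero as $M\to\infty$.
\end{proof}

\section{Preliminaries on ramified covers}\label{s:covers}

Here $K$ is any field of characteristic $p$, and $\pi:Y\to A$ is a cover. If $\pi$ is Galois with group $G$, we write $I$ for the normal subgroup of $G$ generated by the elements which fix some point of $Y(\Kb)$. The first lemma is classical; for a version over an algebraically closed field see \cite[Lemma 3.2]{BHS}.

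\begin{lem}\label{inertia}
Let $\pi$ be Galois with group $G$, and let $H\subset G$ be a subgroup. Then $Y/H\to A$ is \'etale if and only if $I\subset H$. If $Y/H\to A$ is genuinely ramified, then $I$ is transitive on $G/H$.
\end{lem}

\begin{proof}
Let $y\in Y(\Kb)$ have stabilizer $G_y$. The strict henselization of $Y/H$ at the image of $y$ has generic degree $[G_y:G_y\cap H]$ over that of $A$. As $A$ is normal, the morphism is \'etale there exactly when this degree is one. This proves the first claim. The second follows since $Y/H\to A$ factors through the \'etale cover $Y/IH\to A$.
\end{proof}

Normalization does not commute with inseparable base change. The next two lemmas say that ramification nevertheless survives it.

\begin{lem}\label{extension}
If $Y$ is not geometrically irreducible, then $\pi(Y(K))\subset B_\pi$. If $Y$ is geometrically irreducible and $\pi$ is ramified, then for every field $K'\supset K$ the normalization of $Y_{K'}$ is a ramified cover of $A_{K'}$.
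\end{lem}

\begin{proof}
A rational point outside $R_\pi$ makes $Y$ geometrically connected. Then the normal scheme $Y_{K^s}$ is irreducible, and so $Y$ is geometrically irreducible.

Suppose now that the normalization of $Y_{K'}$ is \'etale over $A_{K'}$. We may take $K'$ algebraically closed. Since $A$ is proper, this \'etale cover comes from an \'etale cover $Y^\dagger$ of $A_{K^s}$ \cite[IX.4.10, X.1.8]{SGA1}. Over $U=(A\setminus B_\pi)_{K^s}$, the scheme of isomorphisms between $Y^\dagger$ and $Y_{K^s}$ is finite \'etale, and it has a section after extension to $K'$. Its connected components are geometrically connected, so it already has a section over $U$. By normality $Y_{K^s}\simeq Y^\dagger$, and $\pi$ is \'etale.
\end{proof}

\begin{lem}\label{isogeny}
Let $\psi:A'\to A$ be an isogeny followed by a translation, and let $Y'$ be the normalization of $Y\times_AA'$.
\begin{enumerate}
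\item If $B$ is a prime divisor of $A$, the multiplicities of the components of $\psi^*B$ are powers of $p$.
\item If a prime divisor $R'$ of $Y'$ maps into $R_\pi$, then $Y'\to A'$ is not \'etale at its generic point.
\end{enumerate}
\end{lem}

\begin{proof}
The morphism $\psi$ is a radicial morphism followed by an \'etale one. So, if $B'$ is a prime divisor above $B$, the fraction field $M'$ of the strict henselization at $B'$ is purely inseparable over the corresponding field $M$ at $B$. This gives (1). In (2), the image of $R'$ in $Y$ defines a separable extension of $M$ of degree $>1$. Its tensor product with $M'$ is again a field, of the same degree over $M'$, and it is the extension defined by $R'$.
\end{proof}

\section{Contact with the ramification divisor: a lower bound}\label{s:lower}

A divisor on $Y$ need not be met by rational points as often as its image is. This section shows that the ramification divisor cannot be avoided. We let $h\ge0$ be an ample Weil height on $A$.

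\begin{prp}\label{lower}
Let $\pi:Y\to A$ be a ramified cover with $Y$ geometrically irreducible. There are a dense open set $A^\circ\subset A\setminus B_\pi$ and a constant $c$ such that, whenever $y\in Y(K)$ and $P=\pi(y)\in A^\circ$,
\[
h_{B_\pi}(P)\le c\,h_{R_\pi}(y)+c\sqrt{\bigl(1+h_{R_\pi}(y)\bigr)\bigl(1+h(P)\bigr)} .
\]
\end{prp}

\begin{proof}
Write $n=\deg\pi$, $R=R_\pi$ and $B=B_\pi$. We may replace $K$ by a finite separable extension.

\smallskip
\emph{Step 1: a curve of translations.} We find a smooth, projective and geometrically connected curve $\Gamma\subset A$ through $0$ such that $\pi^{-1}(a+\Gamma)$ is geometrically integral for all $a$ in a dense open set $A^\circ$. If $g=1$, take $\Gamma=A$. Otherwise, let $\Gamma_0$ be a general complete intersection curve. It is smooth, is not contained in $B$, and avoids the set over which $\pi$ is not flat, since that set has codimension at least two. Its inverse image is geometrically irreducible by Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}. Being flat and generically \'etale over $\Gamma_0$, this inverse image is geometrically integral. The curves $\pi^{-1}(a+\Gamma_0)$ form a proper family which is flat near $a=0$, so they are geometrically integral for general $a$ \cite[12.2.4]{EGA}. After extending $K$, we translate $\Gamma_0$ to pass through $0$. We also remove $B$ from $A^\circ$.

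\smallskip
\emph{Step 2: models.} The N\'eron model $\cN\to C$ of $A$ is quasi-projective \cite[6.4]{BLR}, hence open in a normal projective model $\cA$. Let $\pi:\cY\to\cA$ be the normalization of $\cA$ in the function field of $Y$. We compute $h_R$ and $h_B$ with the closures $\overline R\subset\cY$ and $\overline B\subset\cA$. We take $h(P)=\deg P^*\cL$, where $\cL$ is an ample line bundle on $\cA$ such that $\mathcal I_{\overline R}\otimes\pi^*\cL$ is globally generated.

For $U\subset\cA$ open affine and $\theta\in\cO(\pi^{-1}U)$, let $\chi_\theta\in\cO(U)[X]$ be the characteristic polynomial of $\theta$. The elements $\chi_\theta'(\theta)$ generate a coherent ideal $\dd\subset\cO_\cY$. This is the unit ideal at any closed point $z$ where $\pi$ is \'etale. Indeed, if $\theta$ takes the value $1$ at $z$ and $0$ at the other points of the fibre, then $\chi_\theta$ reduces to $(X-1)X^{n-1}$ at $\pi(z)$. By (H2), the height attached to $\dd$ satisfies
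\begin{equation}\label{different}
h_\dd\le c\,h_R+O(1).
\end{equation}

Let $\cG\to C$ be a regular projective model of $\Gamma$, and let $\cG^\circ$ be its smooth locus over $C$. The point $0$ extends to a section $\zs\subset\cG^\circ$.

Now fix $y$ and $P$ as in the statement. By the N\'eron property, $t_P|_\Gamma$ extends to $\tau:\cG^\circ\to\cN$. Let $\phi:\Sigma\to\cG$ be the normalization of $\cG$ in the function field of $\pi^{-1}(P+\Gamma)$. It is finite of degree $n$, and $\tau$ lifts to a morphism $\phi^{-1}(\cG^\circ)\to\cY$. Since $P\notin B$, we have
\[
\phi^*\zs=\sigma+\sigma',
\]
where $\sigma\simeq C$ is the section defined by $y$, and $\sigma'$ is the reduced divisor defined by the other points of $\pi^{-1}(P)$. On the normal surface $\Sigma$ we use Mumford's intersection numbers \cite[Examples 7.1.16 and 8.3.11]{Fu}.

\smallskip
\emph{Step 3: we have $\sigma\cdot\sigma'\le h_\dd(y)$.} Let $z\in\sigma$ lie above $v\in C(k)$. Choose $\theta$ such that $\chi_\theta'(\theta)(y)$ has order $\la_{\dd,v}(y)$ at $v$. Let $\theta_0\in\cO_{C,v}$ be the value of $\theta$ at $y$, and let $\chi_0\in\cO_{C,v}[X]$ be the restriction of $\chi_\theta$ along $P$. Write $\chi_0=(X-\theta_0)\chi_1$, and consider the function $u=\chi_1(\theta)\in\cO_{\Sigma,z}$.

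Its restriction to $\sigma$ is $\chi_0'(\theta_0)$, which has order $\la_{\dd,v}(y)$. In particular $\theta_0$ is a simple root of $\chi_0$. But $\chi_0$ is the characteristic polynomial of $\theta$ on the \'etale $K$-scheme $\pi^{-1}(P)$. So $\theta\ne\theta_0$ at the other points of this scheme, and $u$ vanishes on $\sigma'$. Local intersection numbers of effective divisors without common component are non-negative. Therefore
\[
(\sigma\cdot\sigma')_z\le(\sigma\cdot\operatorname{div}u)_z=\la_{\dd,v}(y),
\]
and it remains to sum over $z$.

\smallskip
\emph{Step 4: a nef divisor.} Choose a resolution $S\to\Sigma$ on which the rational map to $\cY$ is a morphism and $\mathcal I_{\overline R}\cO_S=\cO_S(-E)$ is invertible. Let $f:S\to\cG$ be the composition with $\phi$, and let $N$ be the pull-back of $\cL$ to $S$. By the choice of $\cL$, the class $H=N-E$ is nef.

We claim that $f_*E\ge\tau^*\overline B$ on $\cG^\circ$. Let $w$ be a prime divisor of $\cG^\circ$, and let $U\subset\cN$ be an open affine set containing the image of its generic point. A general $k$-linear combination $u$ of generators of $\mathcal I_{\overline R}(\pi^{-1}U)$ has, along each prime divisor of $S$ dominating $w$, the same order as $E$. So the multiplicity of $w$ in $f_*E$ is the order along $w$ of the norm of $u$ from $S$ to $\cG$. This norm is the pull-back by $\tau$ of the norm of $u$ from $\cY$ to $\cA$, and the latter vanishes on $\overline B$. The claim follows.

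Neither divisor in the claim contains $\zs$, because $P\notin B$. Hence $E\cdot f^*\zs\ge h_B(P)$. Near $f^{-1}(\zs)$ we have $N=f^*\tau^*\cL$, so that $N\cdot f^*\zs=n\,h(P)$. Thus
\begin{equation}\label{H1}
H\cdot f^*\zs\le n\,h(P)-h_B(P).
\end{equation}
Let $\sigma^*$ be Mumford's pull-back of $\sigma$ to $S$. It is the strict transform of $\sigma$ plus an effective $\mathbb Q$-divisor. As $H$ is nef,
\begin{equation}\label{H2}
H\cdot\sigma^*\ge h(P)-h_R(y).
\end{equation}

\smallskip
\emph{Step 5: the Hodge index theorem.} Let $F$ be a fibre of $S\to C$, and put $a=H\cdot F$. Then $0\le a\le N\cdot F=n\deg(\cL|_\Gamma)$, so $a$ is bounded independently of $P$. The classes
\[
\xi=\sigma^*-\frac1n\,f^*\zs\qquad\text{and}\qquad\xi'=H-\frac an\,f^*\zs
\]
are orthogonal to $F$. From $\sigma^*\cdot f^*\zs=\zs^2$ and $(f^*\zs)^2=n\,\zs^2$ we get $\xi\cdot f^*\zs=0$. So \eqref{H1} and \eqref{H2} give
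\[
\xi\cdot\xi'=\xi\cdot H\ge\frac1n\,h_B(P)-h_R(y).
\]
Next, $\sigma^2=\zs^2-\sigma\cdot\sigma'$. By Step 3,
\[
-\xi^2=\sigma\cdot\sigma'-\Bigl(1-\frac1n\Bigr)\zs^2\le h_\dd(y)+|\zs^2| .
\]
Finally, $H^2\ge0$ and \eqref{H1} give
\[
-\xi'^2=-H^2+\frac{2a}n\,H\cdot f^*\zs-\frac{a^2}n\,\zs^2\le2a\,h(P)+a^2|\zs^2| .
\]
The surface $S$ is connected, and $F$ is a non-zero class with $F^2=0$. By the Hodge index theorem, the intersection form is negative semi-definite on $F^\perp$. Hence $(\xi\cdot\xi')^2\le\xi^2\,\xi'^2$. Together with \eqref{different}, the last three displays prove the proposition.
\end{proof}

\section{Descent along the Frobenius morphism}\label{s:frob}

Let $q=p^m$. Write $\Fr:A\to A^{(q)}$ and $V:A^{(q)}\to A$ for the $m$-fold Frobenius and Verschiebung isogenies, so that $V\circ\Fr=[q]$. Transporting $A$ along the isomorphism $K\simeq K^q$ gives an abelian variety $A_1$ over $K^q$ with
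\[
A^{(q)}=A_1\otimes_{K^q}K\qquad\text{and}\qquad\Fr(A(K))=A_1(K^q).
\]
For $P\in A(K)$ we put $\psi_P=t_P\circ V$. This morphism sends $A_1(K^q)$ onto the coset $P+qA(K)$.

Let $L_q=(K^s)^q$ be the separable closure of $K^q$. We say that an effective divisor on $A^{(q)}_{\Kb}$ \emph{descends} if it is the pull-back of a divisor on $A_1\otimes L_q$. By the \emph{parts} of an effective divisor we mean its irreducible components, each taken with its multiplicity.

Let $D\ne0$ be an effective divisor on $A_{\Kb}$ with irreducible support. The finite group $\Delta=\ker(V)(\Kb)$ permutes the parts of $\psi_P^*D$ transitively. We denote by $\eta_m(D,P)$ the proportion of these parts which descend. Since
\begin{equation}\label{shift}
t_x^*\psi_P^*D=\psi_{P+V(x)}^*D,
\end{equation}
this number depends only on $P$ modulo $qA(K)$.

\begin{prp}\label{rare}
Let $\Om$ be mobile, and let $\eta_m(D)$ be the mean value of $\eta_m(D,P)$ over $P\in\Om/p^m\Om$. Then $\eta_m(D)\to0$ as $m\to\infty$.
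\end{prp}

\begin{proof}
Suppose that $\eta_m(D)\ge1/s$ for a fixed integer $s$ and infinitely many $m$. Take one such $m$, a point $P_0\in\Om$, and a part $D_0$ of $D'=\psi_{P_0}^*D$ which descends. Then $A_2=A^{(q)}/\Stab(D_0)$ is an abelian variety defined over $L_q$. The map $x\mapsto t_x^*D_0$ embeds it, over $L_q$, in the Hilbert scheme of $A_1$. So $t_x^*D_0$ descends if and only if the image of $x$ lies in $A_2(L_q)$.

Let $\Theta=V^{-1}(\Om)\subset A^{(q)}(\Kb)$, and let $\Theta_0\subset\Theta$ be the inverse image of $A_2(L_q)$. It is a subgroup containing $\Fr(\Om)$. As $x$ runs through $V^{-1}(P)$, the divisor $t_x^*D_0$ runs through the parts of $\psi_{P_0+P}^*D$ by \eqref{shift}, and each part occurs equally often. Hence $\eta_m(D,P_0+P)$ equals $1/[\Delta:\Delta\cap\Theta_0]$ if $P\in V(\Theta_0)$, and is zero otherwise. It follows that $\eta_m(D)=1/[\Theta:\Theta_0]$, so
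\begin{equation}\label{index}
[\Theta:\Theta_0]\le s.
\end{equation}

\smallskip
\noindent\emph{Claim.} $\Stab(D_0)$ is an open subgroup of $\Stab(D')$.

\smallskip
The parts $D_j$ of $D'$ are translates of $D_0$, so $\Stab(D_0)\subset\Stab(D')$. Let $H$ be the identity component of $\Stab(D')$, and let $\mu,\mathrm{pr}:H\times A^{(q)}\to A^{(q)}$ be the action and the projection. As $H$ is connected, $\mu^*D_j$ and $\mathrm{pr}^*D_j$ have the same irreducible support, and these supports are distinct for distinct $j$. Since $\sum\mu^*D_j=\sum\mathrm{pr}^*D_j$, the divisors $\mu^*D_0$ and $\mathrm{pr}^*D_0$ agree at their generic point. They have no embedded points, because group schemes of finite type over a field are Cohen--Macaulay. So they are equal, which proves the Claim.

\smallskip
Let $\overline A=A_{\Kb}/\Stab(D)$. This is a non-zero abelian variety which does not depend on $m$. By faithful flatness, $\Stab(D')=V^{-1}(\Stab(D))$. The Claim therefore shows that $V$ induces an \emph{\'etale} isogeny $(A_2)_{\Kb}\to\overline A$. Its kernel is the image of $\Delta$, since $\Delta$ is transitive on the $D_j$. Let $A_3$ be the quotient of $A_2$ by the image of $\Delta\cap\Theta_0$. This image consists of $L_q$-rational points, so $A_3$ is defined over $L_q$. By \eqref{index}, the induced \'etale isogeny
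\[
w:(A_3)_{\Kb}\longrightarrow\overline A
\]
has degree at most $s$. Fix generators $P_1,\ldots,P_l$ of $\Om$, with images $\overline P_i$ in $\overline A$. Again by \eqref{index}, there are points $x_i\in A_3(L_q)$ with $w(x_i)=s!\,\overline P_i$.

The fundamental group of $\overline A$ is topologically finitely generated \cite[XI.2.1]{SGA1}. So over $\Kb$ there are only finitely many possibilities for $(A_3,w,x_1,\ldots,x_l)$, up to isomorphism. Consequently one and the same $(A_3,x_1,\ldots,x_l)$ has a model over $L_q$ for infinitely many $q$.

Give $A_3$ a polarization and a level structure of large level prime to $p$, over $\Kb$. As $L_q$ is separably closed, both are defined on each of these models \cite[\S3]{Co}. Let $\mathcal U$ be the $l$-fold fibre power of the universal abelian scheme over the corresponding fine moduli scheme \cite[Theorem 7.9]{GIT}, taken over $k$. Our data define a point of $\mathcal U(\Kb)$ which lies in $\mathcal U(L_q)$ for infinitely many $q$. An element of a finite separable extension of $K$ which is a $q$-th power in $K^s$ is a $q$-th power in that extension. So the intersection of these fields $L_q$ is $k$, and our point lies in $\mathcal U(k)$.

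Thus $A_3$ and the $x_i$ are constant. Hence all the $\overline P_i$ have canonical height zero, which contradicts the mobility of $\Om$.
\end{proof}

We now bring in a cover $\pi:Y\to A$. Fix $P_0\in A(K)$, write $\psi=\psi_{P_0}$, and let $Y'$ be the normalization of $Y\times_AA^{(q)}$; it may be disconnected. The projection $A^{(q)}\to A_1$ is a universal homeomorphism. Hence the restriction of $Y'$ to $U=\psi^{-1}(A\setminus B_\pi)$ comes from a finite \'etale scheme over the corresponding open set $U_1\subset A_1$ \cite[IX.4.10]{SGA1}. Let $Y_1$ be the normalization of $A_1$ in this scheme. We obtain a finite morphism
\[
\beta:Y'\longrightarrow Y_1\otimes_{K^q}K,
\]
which is an isomorphism over $U$. The fibres of $Y_1$ over $U_1$ are \'etale and $K/K^q$ is purely inseparable. Therefore
\begin{equation}\label{rational}
\text{a point of $Y'(K)$ lying above $U_1(K^q)$ comes from $Y_1(K^q)$.}
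\end{equation}

For a prime divisor $R'$ of $Y'$ with image $R_1$ in $Y_1$, we say that $\beta$ is an \emph{isomorphism at $R'$} if the inclusion $\cO_{Y_1,R_1}\otimes_{K^q}K\subset\cO_{Y',R'}$ is an equality. Choose $\nu$ such that $p^\nu$ bounds the multiplicities of the discriminant divisor of $\pi$. Note that $\nu$ is independent of $m$ and $P_0$, and is unaffected by separable extensions of $K$.

\begin{lem}\label{disc}
Let $R'$ be a prime divisor of $Y'$ which maps into $R_\pi$. Let $B'\subset A^{(q)}$ and $B\subset A$ be its images, and let $e$ be the multiplicity of $B'$ in $\psi^*B$. If $\beta$ is an isomorphism at $R'$, then the divisor $p^\nu eB'$ is defined over $K^q$.
\end{lem}

\begin{proof}
Let $B_1$ be the image of $B'$ in $A_1$. Its pull-back to $A^{(q)}$ is $e_1B'$, where $e_1$ is a power of $p$. Let $\delta'$ be the valuation of the discriminant of $\widehat\cO_{Y',R'}$ over $\widehat\cO_{A^{(q)},B'}$, and define $\delta_1$ in the same way for $R_1$ and $B_1$. By hypothesis the first extension is the base change of the second, so $\delta'=e_1\delta_1$. By Lemma \ref{isogeny}(2) we have $\delta'\ge1$, and hence $e_1\le\delta'$.

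On the other hand, the discriminant of $Y\times_AA^{(q)}$ has multiplicity at most $p^\nu e$ along $B'$. Normalizing, and then passing to one local factor, can only lower it. So $e_1\le p^\nu e$. Both sides are powers of $p$ by Lemma \ref{isogeny}(1). Hence $p^\nu eB'$ is a multiple of the pull-back of $B_1$.
\end{proof}

\begin{lem}\label{avoid}
Suppose that $\beta$ is not an isomorphism at the prime divisor $R'$. Then there are a closed set $Z\subset Y'$ of codimension at least two and a constant $c$ such that
\[
\la_{R'}(y')\lesssim c\,\la_Z(y')
\]
for all $y'$ in a dense open subset of $Y'$ which come from $Y_1(K^q)$.
\end{lem}

\begin{proof}
We may work on the connected component containing $R'$. Choose $t\in K\setminus K^p$, so that $1,t,\ldots,t^{q-1}$ is a basis of $K$ over $K^q$. Write $z\in K$ as $\sum z_it^i$ with $z_i\in K^q$. Each $\cO_{C,v}$ is a finite module over $\cO_{C,v}^q$, and the $t^i$ form a basis for almost all $v$. So there are constants $c_v$, almost all zero, such that $v(z)\ge0$ implies $v(z_i)\ge-c_v$. Multiplying an arbitrary $z$ by the $q$-th power of a suitable element, we get
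\begin{equation}\label{poles}
\max(0,-v(z_i))\le q\max(0,-v(z))+c_v .
\end{equation}

By hypothesis there is a function $u=\sum u_it^i\in\cO_{Y',R'}$, where the $u_i$ are rational functions on $Y_1$, such that some $u_j$ is not in $\cO_{Y_1,R_1}$. Then $u_j$ has a pole along $R'$, while $u$ has none. Let $Z$ be the union of the loci of indeterminacy of $u$ and $u_j$, and of the intersection of $R'$ with the polar divisor of $u$. As $Y'$ is normal, $Z$ has codimension at least two.

We work on the closure of the graph of $(u,u_j)$ in $Y'\times\PP^1\times\PP^1$, and use the same names for $R'$, $Z$ and their inverse images. Let $D$ and $D_j$ be the pull-backs of $\infty$ by the two projections to $\PP^1$. As sets,
\[
R'\subset D_j\cup Z\qquad\text{and}\qquad R'\cap D\subset Z.
\]
Let $y'$ come from a point of $Y_1(K^q)$ at which all the $u_i$ are regular. Then $u(y')=\sum u_i(y')t^i$ with $u_i(y')\in K^q$. So \eqref{poles} says that $\la_{D_j}\lesssim q\la_D$ at such points. By (H2) and the first inclusion, $\la_{R'}\lesssim c\la_D+c\la_Z$. Since all terms are non-negative, this implies
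\[
\la_{R'}\lesssim c\min(\la_{R'},\la_D)+c\la_Z .
\]
We conclude by (H1), (H2) and the second inclusion.
\end{proof}

\section{Rational points on a ramified cover: the case of a curve}\label{s:curve}

We come to the geometric theorem.

\begin{thm}\label{geometric}
Let $K=k(C)$, let $\Om\subset A(K)$ be mobile, and let $\pi:Y\to A$ be a ramified cover. Then $\Om\cap\pi(Y(K))$ has density zero in $\Om$.
\end{thm}

It results from comparing Proposition \ref{lower} with the upper bound of Proposition \ref{upper} below. We explain the comparison first.

\begin{proof}[Proof of Theorem \ref{geometric}]
By Lemma \ref{extension} and Lemma \ref{closed}(2), we may assume $Y$ geometrically irreducible. By Lemma \ref{closed}(2) we may also ignore the points outside the open set $A^\circ$ of Proposition \ref{lower}.

Let $0<\ep<1$. According to Proposition \ref{upper}, there are at most $(\ep+o(1))\#\Om_T$ points $P\in\Om_T\setminus B_\pi$ having a lift $y\in Y(K)$ with $h_{R_\pi}(y)>\ep T^2$. For any other point $P\in\Om_T\cap A^\circ$ which lifts, Proposition \ref{lower} gives
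\[
h_{B_\pi}(P)\le c\sqrt\ep\;T^2
\]
when $T$ is large, with $c$ independent of $\ep$. By Lemma \ref{large}, the upper limit of the proportion of such points tends to zero with $\ep$.
\end{proof}

\begin{prp}\label{upper}
Keep the hypotheses of Theorem \ref{geometric}, and let $\ep>0$. Then for all $P\in\Om_T\setminus B_\pi$, with at most $(\ep+o(1))\#\Om_T$ exceptions, every $y\in Y(K)$ above $P$ satisfies
\[
h_{R_\pi}(y)\le\ep T^2.
\]
\end{prp}

\begin{proof}
After a finite separable extension of $K$, the components $B$ of $B_\pi$ are geometrically irreducible. Choose $c_0$ such that $h_B\le c_0T^2$ on $\Om_T\setminus B$ for each of them, and take $\nu$ as in Section \ref{s:frob}. By Proposition \ref{rare}, we can fix $q=p^m$ such that
\[
\sum_B\eta_m(p^\nu B)\le\frac{\ep^2}{3c_0}.
\]
Then the inequality
\begin{equation}\label{goodcoset}
\sum_B\eta_m(p^\nu B,P_0)\le\frac\ep{3c_0}
\end{equation}
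holds for a proportion at least $1-\ep$ of the cosets $P_0+q\Om$. It is enough to prove the bound on each of these finitely many cosets, with $o(T^r)$ exceptions, where $r$ is the rank of $\Om$.

Fix such a $P_0$, and let $\psi$, $Y'$, $Y_1$ and $\beta$ be as in Section \ref{s:frob}. After a further separable extension, the components of $\psi^*B_\pi$ are geometrically irreducible. Write
\[
\psi^*B_\pi=D^++D^-,
\]
where $D^+$ is the sum of those parts $eB'$ for which $p^\nu eB'$ descends, and $D^-$ is the sum of the others.

Let $P=P_0+qP'\in\Om_T\setminus B_\pi$ with $P'\in\Om$, and let $y\in Y(K)$ lie above $P$. Put $Q=\Fr(P')\in A_1(K^q)$, so that $\psi(Q)=P$. The pair $(y,Q)$ is a point $y'\in Y'(K)$, and it comes from $Y_1(K^q)$ by \eqref{rational}. Since $R_\pi$ is a subscheme of $\pi^{-1}(B_\pi)$, we have
\[
\la_{R_\pi}(y)\lesssim\la_{D^+}(Q)+\la_{D^-}(Q).
\]
Let $X\subset Y'$ be the intersection of the inverse images of $R_\pi$ and $D^-$. As all terms are non-negative, (H1) gives
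\begin{equation}\label{split}
\la_{R_\pi}(y)\lesssim\la_{D^+}(Q)+\min\bigl(\la_{R_\pi}(y),\la_{D^-}(Q)\bigr)\approx\la_{D^+}(Q)+\la_X(y').
\end{equation}

We estimate the two terms. For each $B$, the parts of $\psi^*B$ are translates of one another over $\Kb$, and so are algebraically equivalent. Also, $Q$ is the image of a point of norm $O(T)$ under the homomorphism $\Fr:\Om\to A^{(q)}(K)$. Therefore (H4) and \eqref{goodcoset} give
\[
h_{D^+}(Q)=\sum_B\eta_m(p^\nu B,P_0)\,h_B(P)+O(T)\le\frac\ep3T^2+O(T).
\]

Next, let $R'$ be a component of $X$ of codimension one in $Y'$. It maps into $R_\pi$ and lies above a part of $D^-$. By Lemma \ref{disc}, the morphism $\beta$ is not an isomorphism at $R'$, so Lemma \ref{avoid} applies to it. Let $Z\subset A$ be the image of the union of the closed sets given by that lemma and of the components of $X$ of higher codimension. Since $Y'\to A$ is finite, $Z$ has codimension at least two. By (H1) and (H2),
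\[
h_X(y')\le c\,h_Z(P)+O(1)
\]
for $P$ outside a proper closed subset of $A$ containing $Z$. Here $c$ depends on $m$ and $P_0$, but not on $T$. By Lemma \ref{closed}(2) and Proposition \ref{gcd}, we get $h_X(y')\le\ep T^2/3$ for all $P$ but $o(T^r)$. Summing \eqref{split} over $v$ ends the proof.
\end{proof}

\section{Rational points on a ramified cover: Hilbert's theorem}\label{s:hilbert}

If $\pi$ is Galois with group $G$ and $P\in A(K)\setminus B_\pi$, we write $G_P\subset G$ for the decomposition group at $P$, which is well defined up to conjugation. Recall that $A(K)$ is finitely generated when $K$ is, by the Lang--N\'eron theorem \cite{Co}.

\begin{thm}\label{main}
Let $K$ be a finitely generated field of characteristic $p$, let $\Om\subset A(K)$ be a Zariski dense subgroup, and let $\pi:Y\to A$ be a cover.
\begin{enumerate}
\item If $\pi$ is ramified, then $\Om\cap\pi(Y(K))$ has density zero.
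\item If $\pi$ is Galois, then the set of $P\in\Om\setminus B_\pi$ such that $I\subset G_P$ has density one, and is a union of cosets of subgroups of finite index.
\item If $\pi$ is genuinely ramified, then the set of $P\in\Om$ such that $\pi^{-1}(P)$ is integral has density one, and contains a coset of a subgroup of finite index.
\end{enumerate}
\end{thm}

To apply Theorem \ref{geometric}, we restrict to a generic line.

\begin{lem}\label{line}
Under the hypotheses of Theorem \ref{main}, there is an embedding of $K$ in a field of the form $k(C)$ for which $\Om$ is mobile.
\end{lem}

\begin{proof}
Since $\Om$ is infinite, so is $K$. Write it as a finite extension of $\FF_p(x)=\FF_p(x_1,\ldots,x_d)$, with $d\ge1$. Let $a_1,\ldots,a_d,t$ be new variables, and put
\[
b_i=x_i-a_it,\qquad k_0=\FF_p(a,b),\qquad k=\overline{k_0}.
\]
Then $k_0(t)=\FF_p(x)(a,t)$. We embed $\Kb$ in $\overline{k(t)}$, and let $k(C)$ be the compositum of $K$ and $k(t)$.

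Each finite extension $K_1$ of $K$ has only finitely many elements of bounded height over $k(t)$. Indeed, if $u_1,u_2\in\FF_p[x]$ are coprime, then $u_1(at+b)$ and $u_2(at+b)$ are coprime in $k[t]$ by Gauss's lemma, and have the same degrees as $u_1$ and $u_2$. This proves the assertion for $\FF_p(x)$. The minimal polynomial of $z\in K_1$ over $\FF_p(x)$ stays irreducible over the purely transcendental extension $k_0(t)$. So all its roots have the same height as $z$. If that height is bounded, there are only finitely many possibilities for the coefficients.

Abelian subvarieties of $A$ over $\overline{k(t)}$ are defined over $\Kb$ \cite[\S3]{Co}. So, up to isogeny, a non-zero quotient of $A$ is defined over some $K_1$. The image of $\Om$ in it is Zariski dense, hence an infinite set of $K_1$-points. By what precedes, the height is unbounded on this set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
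We embed $K$ in $k(C)$ as in Lemma \ref{line}. By Lemma \ref{closed}(2), the points of $B_\pi$ can be ignored in all density statements.

(1) By Lemma \ref{extension} we may assume $Y$ geometrically irreducible, and then the normalization of $Y_{k(C)}$ is a ramified cover. Each point of $Y(K)$ above $A\setminus B_\pi$ lifts to it. Now apply Theorem \ref{geometric}.

(2) The point $P$ lifts to a $K$-point of $Y/G_P$. If $I\not\subset G_P$, this cover is ramified by Lemma \ref{inertia}. Applying (1) to the finitely many subgroups of $G$ not containing $I$, we obtain the statement on density.

Let now $P\in\Om\setminus B_\pi$ satisfy $I\subset G_P$. Put $N=\#G$, let $\psi:A\to A$ be $x\mapsto P+Nx$, and let $U=\psi^{-1}(A\setminus B_\pi)$. The pull-back of $Y$ is a $G$-torsor over $U$. Its monodromy group $G_1$, with base point above $0$, contains $G_P$. As $Y/I\to A$ is \'etale, the monodromy in $G/I$ factors through the map induced by $\psi$ on the fundamental groups of $A$. On the geometric fundamental group, $[N]$ induces multiplication by $N$ \cite[XI.2.1]{SGA1}. So the geometric monodromy in $G/I$ is trivial. Hence $G_1$ and $G_P$ have the same image in $G/I$, and $G_1=G_P$.

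We thus have a $G_P$-torsor over $U$ whose fibre at $0$ is connected. Spread out $A$, $U$, this torsor and generators of $\Om$ over a normal $\FF_p$-variety with function field $K$, in such a way that the zero section lies in the model of $U$. By Chebotarev's theorem \cite[Theorem 7]{SeZ}, there are finitely many closed points of this variety whose Frobenius classes along the zero section exhaust the conjugacy classes of $G_P$. Let $\Om'\subset\Om$ be the subgroup of points reducing to zero at all of them; it has finite index. If $Q\in\Om'$, then $Q\in U$, and the decomposition group at $P+NQ$ is a subgroup of $G_P$ which meets every conjugacy class of $G_P$. By Jordan's lemma it equals $G_P$. So the whole coset $P+N\Om'$ lies in our set.

(3) Let $G$ be the group of the Galois closure of $\pi$, and $H$ the subgroup corresponding to $Y$. By Lemma \ref{inertia}, $I$ is transitive on $G/H$. If $P$ is as in (2) for the Galois closure, then $G_P$ is transitive on $G/H$ as well. This means that the \'etale $K$-scheme $\pi^{-1}(P)$ is connected.
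\end{proof}

\begin{rmk}
If $H$ does not contain $I$, then no conjugate of $H$ does, and the points in Theorem \ref{main}(2) do not lift to $Y/H$. Given finitely many covers, apply this to a Galois cover dominating all of them. One finds that both assertions of Theorem \ref{char0} hold in characteristic $p$ for separable covers, with one coset serving for the whole family.
\end{rmk}

Following Corvaja and Zannier \cite{CZ17}, one says that $A$ has the \emph{weak Hilbert property} over $K$ if, for all ramified covers $\pi_1,\ldots,\pi_s$, the points of $A(K)$ which lift to none of them are Zariski dense. By Theorem \ref{main}, over a finitely generated field of characteristic $p$ this holds as soon as $A(K)$ is dense.

\begin{cor}\label{potential}
Let $K$ be a finitely generated, transcendental extension of any field of characteristic $p$. Then every abelian variety over $K$ has the weak Hilbert property over some finite extension of $K$.
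\end{cor}

\begin{proof}
Write $K$ as a finite extension of a field $k_0(t)$, and put $k=\overline{k_0}$, so that $\Kb=\overline{k(t)}$. Choose an isogeny $\prod A_i\to A_{\Kb}$ with simple factors $A_i$. The height is unbounded on $A_i(\Kb)$, since $A_i$ maps finitely onto a projective space. So we can choose a point of positive canonical height in each $A_i$. Their images generate a subgroup $\Om\subset A(K')$, for some finite extension $K'$ of $K$.

A non-zero quotient map of $A_{\Kb}$ has finite kernel on some $A_i$. Hence $\Om$ is mobile over the compositum $kK'$. By Lemma \ref{extension}, Lemma \ref{closed}(2) and Theorem \ref{geometric}, proper closed subsets and images of ramified covers defined over $K'$ all meet $\Om$ in sets of density zero. Finitely many of them cannot exhaust $\Om$.
\end{proof}

\begin{exs}\label{examples}
\begin{enumerate}[(1)]
\item The set in Theorem \ref{main}(1) can be Zariski dense. Let $Y_0\to E_0$ be a ramified cover of an elliptic curve over a finite field, with $Y_0$ geometrically connected, and let $K$ be the function field of $Y_0$. The iterates of the Frobenius endomorphism of $Y_0$ are infinitely many points of $Y_0(K)$. So the cover $Y_0^g\to E_0^g$, whose source is of general type, has a dense set of $K$-points.

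\item Separability cannot be dropped. The morphism $[p]:A\to A$ is not \'etale, yet $p\Om$ has positive density in $\Om$.

\item Mobility cannot be weakened to Zariski density in Theorem \ref{geometric}. If $A$ and $\pi$ are defined over $k$ and $\Om\subset A(k)$, then every point of $\Om$ lifts.

\item Let $\pi:Y\to A_0$ be a genuinely ramified cover over $k$, and let $\gamma:C\to A_0$ be a morphism whose image lies in no translate of a proper abelian subvariety. Then $\gamma$ generates a mobile subgroup of $A_0(k(C))$. Applying Theorem \ref{geometric} and Lemma \ref{inertia} as in the proof of Theorem \ref{main}, we obtain a theorem of Bertini type: the pull-back of $\pi$ along $n\gamma:C\to A_0$ is irreducible at the generic point of $C$ for a set of integers $n$ of density one.
\end{enumerate}
\end{exs}

\end{document}
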